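\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}

\title{Persistence of solutions for real quadratic systems, and the quantum Gilbert--Varshamov bound in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask when a solution of the semidefinite relaxation of a real quadratic system gives rise to an exact solution of the system itself. After a change of variables the system reads $x^TQ_ix=\tr Q_i$, with $Q_1,\dots,Q_m$ orthonormal symmetric $n\times n$ matrices. Barvinok and Rudelson proved solvability when $\|\sum_iQ_i^2\|\le c/m$, a condition that allows only $O(\sqrt n)$ equations. We show that $\|\sum_iQ_i^2\|\le c/\log^2(2m)$ suffices. This allows a number of equations of order $n/\log^2n$ and is optimal up to the logarithmic factor. The proof corrects a Gaussian sample by a Newton-type map whose second iterate is a contraction on a space of Lipschitz functions of the sample. As a consequence, pure quantum codes and $k$-uniform states attain the asymptotic Gilbert--Varshamov bound in every local dimension, prime power or not. We also obtain a rank bound for semidefinite programs and minimal immersions of spheres of small codimension.
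\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns real solutions $x\in\R^n$ of systems of the form
\begin{equation}\label{eq:main}
x^TA_ix=b_i,\qquad i=1,2,\dots,
\end{equation}
with finitely many symmetric matrices $A_i$. Such systems describe frameworks with prescribed bar lengths, quantum states with prescribed marginals, and isometric immersions by eigenfunctions. Over the reals, having many more unknowns than equations does not guarantee a solution.

A standard response is to replace $xx^T$ by a positive semidefinite matrix, which gives the relaxation
\begin{equation}\label{eq:relax}
\tr(A_iX)=b_i,\qquad X\succeq0.
\end{equation}
This problem is convex, and symmetry often supplies an explicit solution. Our aim is to carry such a solution back to \eqref{eq:main}. Substituting $X^{1/2}x$ for $x$ reduces the task to solving
\begin{equation}\label{eq:normal}
x^TQ_ix=\tr Q_i,\qquad i=1,\dots,m,
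\end{equation}
where $Q_1,\dots,Q_m$ is a Frobenius-orthonormal basis of the span of the matrices $X^{1/2}A_iX^{1/2}$.

Barvinok \cite{Barvinok} and Pataki \cite{Pataki} showed that a feasible relaxation has a solution of rank at most $\sqrt{2m}$. Gaussian sampling gives rank $O(\log m)$ if the $A_i$ are positive semidefinite and the equations need only hold approximately \cite{SYZ}. Systems with Gaussian coefficients have been studied by methods specific to that model \cite{MS}. The closest earlier result is the theorem of Barvinok and Rudelson \cite{BR}, who proved by Fourier analysis that \eqref{eq:normal} is solvable when the operator norm $\kappa=\|\sum_iQ_i^2\|$ is at most $c/m$. Since $\kappa\ge m/n$, their criterion stops at $m\asymp\sqrt n$, whereas counting parameters suggests $m\asymp n$. We close this gap up to a logarithmic factor.

To see why the gap matters, consider $N$ quantum systems with $q$ levels each. A pure code of dimension $K$ and distance $d$ is an isometry $U:\C^K\to(\C^q)^{\otimes N}$ such that
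\begin{equation}\label{eq:pure}
U^*EU=q^{-N}\tr(E)\,I_K\quad\text{for every operator $E$ acting on at most $d-1$ sites.}
\end{equation}
For $K=1$ this is a $(d-1)$-uniform state, meaning that all its marginals on $d-1$ sites are maximally mixed \cite{Scott}. The operators $E$ span a space of dimension
\[
V=\sum_{j<d}\binom Nj(q^2-1)^j .
\]
The quantum Gilbert--Varshamov bound asserts that such a code exists when $KV$ is somewhat below $q^N$. It is known when $q$ is a prime power, by counting stabilizer codes over $\mathbb F_q$ \cite{CRSS,AK,FM}. For other $q$ one can take tensor products, but the distance is then limited by the worst prime-power factor; see \cite{FJXY} for uniform states. Haar random codes are available for every $q$, but they correct errors only approximately \cite{MTW}. We know of no earlier proof of the bound for pure codes for any $q$ that is not a prime power. The system \eqref{eq:pure} is quadratic, and reaching the bound requires almost as many equations as unknowns. Our theorem therefore gives it for every $q$.

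Our choice of Newton map follows Bramburger, Holzer and Williams \cite{BHW}, who transfer a steady state of a graphon equation to large networks. They use a Newton map whose derivative is frozen at the limiting solution. That map need not contract in the supremum norm, because the network approximates the graphon only in the weaker cut norm. In the second iterate, however, the error passes through an operator that turns weak smallness into strong smallness.

Here the relaxed solution $I$ takes the place of the graphon, and a Gaussian sample $gg^T$ takes the place of the random network. We meet a similar mismatch of norms. The Newton map contracts in the Euclidean norm only where the correction is small in certain operator norms, and comparing these norms directly leads back to the condition $\kappa\lesssim1/m$. To recover the strong norms from a weak one, we regard the correction as a function of the sample. A Euclidean Lipschitz bound on this function makes its fluctuations small in operator norm. Its mean escapes this argument and is treated as a second unknown. As in \cite{BHW}, our estimates do not make the resulting map a contraction, but they do so for its second iterate.

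Section~\ref{sec:background} collects the norms and Gaussian inequalities that we use, and Section~\ref{sec:results} states the results. Persistence is proved in Section~\ref{sec:proof1} and the rank bound in Section~\ref{sec:proof2}. Section~\ref{sec:examples} treats quantum codes, uniform states and minimal immersions. Section~\ref{sec:discussion} describes what remains open.

\section{Quadratic Maps and Gaussian Samples}\label{sec:background}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. For a random scalar, vector or matrix $\xi$, the symbol $[\xi]_r$ denotes the $L^r$ norm of $|\xi|$, or of $\|\xi\|$ in the matrix case. The letter $C$ denotes absolute constants that may change from line to line.

\subsection{Quadratic maps and their norms}

Let $\cL$ be a space of real symmetric $n\times n$ matrices with orthonormal basis $Q_1,\dots,Q_m$, where $m\ge1$. Set
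\[
\kappa=\kappa(\cL)=\Big\|\sum_iQ_i^2\Big\|,\qquad Q_y=\sum_iy_iQ_i\quad(y\in\R^m).
\]
The matrix $\sum_iQ_i^2$ does not depend on the choice of orthonormal basis, and $\|Q_y\|_F=|y|$. For $x\in\R^n$ define the $n\times m$ matrix $J(x)$ by $J(x)y=Q_yx$, and put
\[
\beta(x,x')=J(x)^Tx'=(x^TQ_ix')_{i\le m}.
\]
The map $J$ is linear, $\beta$ is symmetric and bilinear, and
\begin{equation}\label{eq:norms}
|\beta(x,x')|\le\|J(x)\|\,|x'|,\qquad \|J(x)\|\le\|J(x)\|_F\le\sqrt\kappa\,|x|.
\end{equation}
Symmetry makes $\kappa$ easy to compute.

\begin{lem}\label{lem:schur}
Suppose $\cL$ is invariant under conjugation by a group of orthogonal matrices acting irreducibly on $\R^n$. Then $\kappa=m/n$.
\end{lem}

\begin{proof}
The symmetric matrix $\sum_iQ_i^2$ commutes with the group, so its eigenspaces are invariant. It is therefore scalar, and its trace is $m$.
\end{proof}

\subsection{Two Gaussian inequalities}

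Throughout, $g$ and $g'$ are independent standard Gaussian vectors in $\R^n$.

\begin{lem}[Maurey--Pisier {\cite[Theorem 2.2]{Pisier}}]\label{lem:pisier}
Let $f$ be a locally Lipschitz map from $\R^n$ to a finite-dimensional normed space, with derivative of polynomial growth, and let $r\ge1$. Then
\[
\big(\E\|f(g)-\E f(g)\|^r\big)^{1/r}\le\tfrac\pi2\big(\E\|Df(g)g'\|^r\big)^{1/r}.
\]
\end{lem}

In particular $[f-\E f]_r\le C[\nabla f]_r$ for scalar $f$ and $r\le4$. We also use the elementary bounds $[Mg]_4\le C\|M\|_F$ and $\operatorname{Var}(g^TMg)\le2\|M\|_F^2$ for a fixed matrix $M$.

\begin{lem}\label{lem:nck}
Let $p\ge2$ be even, and let $M$ be a centred Gaussian random matrix with
\[
\|\E MM^T\|\le\sigma^2,\qquad\|\E M^TM\|\le\sigma^2,\qquad\E\|M\|_F^2\le e^p\sigma^2 .
\]
Then $[M]_p\le4\sqrt p\,\sigma$. The third condition follows from the second if $M$ has at most $e^p$ columns.
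\end{lem}

\begin{proof}
The noncommutative Khintchine inequality \cite{LP,Buchholz} states that a centred symmetric Gaussian matrix $H$ satisfies $\E\tr H^p\le(p-1)!!\,\tr(\E H^2)^{p/2}$. Apply it to $H=\left(\begin{smallmatrix}0&M\\M^T&0\end{smallmatrix}\right)$, for which $\|\E H^2\|\le\sigma^2$ and $\tr\E H^2\le2e^p\sigma^2$. This gives $\E\|M\|^p\le2p^{p/2}e^p\sigma^p$.
\end{proof}

Controlling a nonlinear random matrix through its derivative is a known technique; see for instance \cite{HT}.

\section{Main Results}\label{sec:results}

\subsection{Problem setting}

Solutions of \eqref{eq:normal} are the zeros of
\[
F(x)=\beta(x,x)-(\tr Q_i)_{i\le m},\qquad DF(x)=2J(x)^T .
\]
A Gaussian vector solves the system on average, since $\E F(g)=0$. The Gram matrix $G(g)=J(g)^TJ(g)$ satisfies $\E G(g)=I$, so the linearization of the averaged problem is automatically invertible. We look for an exact zero of the form $x=(I+Y)g$ with $Y$ small.

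\subsection{Assumptions and Main Results}

We need a single assumption, in which $c>0$ is an absolute constant.

\begin{hyp}\label{hyp}
The space $\cL$ satisfies $\kappa\le c/\log^2(2m)$.
\end{hyp}

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, under Hypothesis~\ref{hyp}, the system \eqref{eq:normal} has a nonzero real solution. More precisely, there is a symmetric matrix $Y(g)$, depending continuously on $g$, such that
\[
\E\|Y(g)\|\le C\sqrt{\kappa\log(m/\kappa)}
\]
and the following holds with probability at least $1-\kappa/m$. The vector $x=(I+Y(g))g$ solves \eqref{eq:normal}, and the $m$ singular values of $J(x)$ lie in $[0.9,1.1]$.
\end{thm}

Our second result removes the hypothesis at the price of a higher rank.

\begin{thm}\label{thm:rank}
Let $X$ solve \eqref{eq:relax}, and let $\cL$ be the span of the matrices $X^{1/2}A_iX^{1/2}$, with $\dim\cL=m\ge1$. Then \eqref{eq:relax} has a solution of rank at most $\lceil c^{-1}\kappa(\cL)\log^2(2m)\rceil$.
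\end{thm}

Our third result is the Gilbert--Varshamov bound.

\begin{thm}\label{thm:gv}
There is an absolute constant $c'>0$ with the following property. For all integers $q\ge2$ and $N,K,d\ge1$, a pure code \eqref{eq:pure} exists whenever
\[
KV\le\frac{c'\,q^N}{(N\log q)^2}.
\]
\end{thm}

\begin{rmk}\label{rmk:sharp}
Theorems~\ref{thm:main} and \ref{thm:rank} are optimal up to the logarithmic factor. Let $a\ge2$, and let $\cL$ consist of the matrices $S\otimes I_{a-1}$ with $S$ symmetric of size $a$. Then \eqref{eq:normal} asks for an $a\times(a-1)$ matrix $M$ with $MM^T=(a-1)I_a$, which is impossible. Lemma~\ref{lem:schur} gives $\kappa=(a+1)/(2a-2)$, which tends to $1/2$. Likewise, if $X=I$ and $\cL$ contains all symmetric matrices, then $\kappa=(n+1)/2$ and the only solution of \eqref{eq:relax} has rank $n$.
\end{rmk}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof1}

Let $p$ be the least even integer with $p\ge\log(m/\kappa)$, and put $\theta=p\sqrt\kappa$. Hypothesis~\ref{hyp} gives $\kappa\le3c$ and
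\[
\theta\le\sqrt c+\sqrt\kappa\,\big(\log(1/\kappa)+2\big).
\]
By decreasing $c$ we can therefore make $\kappa$, $\theta$ and $1/p$ as small as we wish, uniformly in $m$ and $n$. In particular we assume $p\ge8$ and $\sqrt{p\kappa}\le\theta\le1$. No constant $C$ below depends on $c$.

For $x=g+Q_yg$, the derivative of $F(x)$ with respect to $y$ at $y=0$ is $2G(g)$, whose mean is $2I$. Freezing the derivative at this value gives the Newton step $y\mapsto y-\frac12F(x)$. The residual $F(g)$ has length of order $\sqrt m$, and so does the required correction $\Delta=x-g$. The step contracts only if $\|J(\Delta)\|$ is small, and for this quantity \eqref{eq:norms} gives only the bound $\sqrt{\kappa m}$. We avoid this loss as follows.
\begin{enumerate}
\item In Section~\ref{sec:prelim} we estimate the sample and extend the Newton step from the region where it contracts. We then define a map $\cT$ on Lipschitz functions of the sample.
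\item In Section~\ref{sec:residual} we convert the Lipschitz bound into operator norm bounds.
\item In Section~\ref{sec:T} we show that $\cT$ preserves its domain.
\item In Section~\ref{sec:S} we show that $\cS=\cT\circ\cT$ is a contraction.
\item In Section~\ref{sec:finish} we extract an exact solution from the fixed point.
\end{enumerate}

\subsection{Preliminary Facts}\label{sec:prelim}

\subsubsection{The linearization at the sample}

Define $t(g)=\max_{|w|=1}\|Q_wJ(g)\|_F$.

\begin{lem}\label{lem:sample}
For every fixed $n\times n$ matrix $B$,
\begin{equation}\label{eq:JB}
[J(Bg)]_p\le C\sqrt p\,\Big(\max_{|w|=1}\|Q_wB\|_F+\sqrt\kappa\,\|B\|\Big).
\end{equation}
Moreover $[t(g)]_p\le C\sqrt{p\kappa}$, $[G(g)-I]_p\le C\theta$ and $[J(g)]_p\le C$.
\end{lem}

\begin{proof}
Each Gaussian matrix in this proof has $m\le e^p$ columns, so only the two variance conditions of Lemma~\ref{lem:nck} need checking.

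For $M=J(Bg)$ we have $\E|Mw|^2=\|Q_wB\|_F^2$ and $\E MM^T=\sum_iQ_iBB^TQ_i\preceq\kappa\|B\|^2I$. This proves \eqref{eq:JB}. Taking $B=I$ gives the crude bound $[J(g)]_p\le C\sqrt p$.

Next, $t(g)$ is the norm of the Gaussian matrix $M:w\mapsto(Q_wQ_ig)_{i\le m}\in\R^{nm}$. It satisfies
\[
\E|Mw|^2=\sum_i\|Q_wQ_i\|_F^2\le\kappa|w|^2 .
\]
The block row $(Q_1\ \cdots\ Q_m)$ has norm $\sqrt\kappa$. Hence, for $u=(u_1,\dots,u_m)\in\R^{nm}$,
\[
\E|M^Tu|^2=\sum_j\Big|\sum_iQ_iQ_ju_i\Big|^2\le\kappa\sum_{i,j}|Q_ju_i|^2\le\kappa^2|u|^2 .
\]
Lemma~\ref{lem:nck} with $\sigma^2=\kappa$ gives the bound on $t(g)$.

Finally, Lemma~\ref{lem:pisier} gives $[G(g)-I]_p\le\pi[M]_p$ with $M=J(g)^TJ(g')$. Conditionally on $g$, this matrix is Gaussian. Writing $\E'$ for the expectation in $g'$, we have
\[
\E'|Mw|^2=\|J(g)^TQ_w\|_F^2\le t(g)^2|w|^2,\qquad \E'MM^T\preceq\kappa\|J(g)\|^2I .
\]
Therefore $[G(g)-I]_p\le C\sqrt p\,\big([t(g)]_p+\sqrt\kappa\,[J(g)]_p\big)\le C\theta$. The last claim follows from $\|J(g)\|\le1+\|G(g)-I\|$.
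\end{proof}

\subsubsection{Extending the Newton step}

For deterministic $(g,v,y)\in\R^n\times\R^n\times\R^m$, set
\[
\Delta=v+Q_yg,\qquad\Phi(g,v,y)=y-\tfrac12F(g+\Delta).
\]
Call the triple \emph{admissible} if each of $\|G(g)-I\|$, $\|Q_y\|$ and $\|J(\Delta)\|$ is at most $1/40$.

\begin{lem}\label{lem:extend}
There is a map $\tilde\Phi:\R^n\times\R^n\times\R^m\to\R^m$ that equals $\Phi$ on admissible triples, satisfies $\tilde\Phi(-g,-v,y)=\tilde\Phi(g,v,y)$, and obeys
\begin{equation}\label{eq:lip}
|\tilde\Phi(g_1,v_1,y_1)-\tilde\Phi(g_2,v_2,y_2)|\le3|g_1-g_2|+3|v_1-v_2|+\tfrac1{10}|y_1-y_2| .
\end{equation}
\end{lem}

\begin{proof}
Take two admissible triples, and put
\[
h_1=g_1+\tfrac12(\Delta_1+\Delta_2),\qquad h_2=\tfrac12(g_1+g_2)+\Delta_2 .
\]
Admissibility gives $\|J(g_j)\|\le1.02$, and so $\|J(h_j)\|\le1.045$. By bilinearity,
\begin{align*}
\Phi_1-\Phi_2&=(y_1-y_2)-\beta(h_1,\Delta_1-\Delta_2)-\beta(h_2,g_1-g_2),\\
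\Delta_1-\Delta_2&=(v_1-v_2)+J(g_1)(y_1-y_2)+Q_{y_2}(g_1-g_2).
\end{align*}
After substitution, the coefficient of $y_1-y_2$ is
\[
I-G(g_1)-\tfrac12J(\Delta_1+\Delta_2)^TJ(g_1),
\]
which has norm at most $0.06$. The coefficients of $g_1-g_2$ and $v_1-v_2$ have norm at most $1.1$. By Cauchy--Schwarz, $\Phi$ is then $1$-Lipschitz on the admissible set for the Euclidean norm $(9|g|^2+9|v|^2+|y|^2/100)^{1/2}$.

Kirszbraun's theorem \cite{Kirszbraun} says that a Lipschitz map from a subset of one Euclidean space to another extends to the whole space with the same constant. This gives \eqref{eq:lip}. Both $\Phi$ and the admissible set are invariant under $(g,v)\mapsto(-g,-v)$, so we may average the extension over this symmetry.
\end{proof}

\subsubsection{The map $\cT$}

From now on $g$ is Gaussian again. Let $\cX$ be the set of pairs $(y,Z)$ such that
\begin{itemize}
\item $y:\R^n\to\R^m$ is even and $7$-Lipschitz, with $\E y(g)=0$;
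\item $Z$ is a deterministic symmetric matrix with $\|Z\|\le\sqrt{p\kappa}$.
\end{itemize}
This set contains $(0,0)$ and is complete for the metric $[y_1-y_2]_2+\|Z_1-Z_2\|_F$.

To a pair in $\cX$ we attach the random vectors
\[
\Delta=Zg+Q_{y(g)}g,\qquad x=g+\Delta,\qquad\rho=\tilde\Phi-\Phi,
\]
where $\Phi$ and $\tilde\Phi$ are evaluated at $(g,Zg,y(g))$. Let $\Omega$ be the event that this triple is admissible, so that $\rho=0$ on $\Omega$. Define $\cT(y,Z)=(y^+,Z^+)$ by
\begin{equation}\label{eq:T}
y^+=\tilde\Phi-\E\tilde\Phi,\qquad Z^+=Z-\tfrac12\big(\E xx^T-I\big)+Q_{\E\rho}.
\end{equation}
The first component is the centred Newton step. The second is a Newton step for the covariance of $x$, with an extra term that accounts for the extension.

We do not project $Z^+$ onto $\cL$. That projection can have a large norm when matrices are measured in the operator norm, and this is the reason for treating the mean of the correction separately.

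\subsection{Residual Estimates}\label{sec:residual}

The next lemma passes from the weak norm to the strong ones. Its only input on $y$ is the Euclidean bound $\|Dy\|\le7$, together with evenness and centring.

\begin{lem}\label{lem:strong}
For every $(y,Z)\in\cX$ the following hold.
\begin{enumerate}
\item[(a)] $[Q_y]_p\le C\sqrt{p\kappa}$ and $[J(\Delta)]_p\le C\theta$.
\item[(b)] $\mathbb P(\Omega^c)\le\kappa/m$.
\item[(c)] $[u^TQ_yg]_4\le C\sqrt\kappa$ and $[u^T\Delta]_4\le C\sqrt{p\kappa}$ for each unit vector $u\in\R^n$.
\item[(d)] $|\E\rho|\le C\sqrt\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $\E Q_y=0$, Lemma~\ref{lem:pisier} reduces the first bound to one for $M=Q_{Dy\,g'}$. Fix $g$, and diagonalize
\[
Dy\,Dy^T=\sum_k\lambda_kw_kw_k^T,\qquad0\le\lambda_k\le49 .
\]
The matrices $Q_{w_k}$ form an orthonormal basis of $\cL$. Hence
\[
\E'M^2=\sum_k\lambda_kQ_{w_k}^2\preceq49\kappa I,\qquad\E'\|M\|_F^2\le49m\le49\kappa e^p .
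\]
Lemma~\ref{lem:nck} gives $[Q_y]_p\le C\sqrt{p\kappa}$.

The function $\Delta$ is odd, hence centred, and its derivative is
\[
B=Z+Q_y+J(g)\,Dy .
\]
For $|w|=1$ we have
\[
\|Q_wB\|_F\le\|Z+Q_y\|+7t(g),\qquad\|B\|\le\|Z+Q_y\|+7\|J(g)\| .
\]
Apply Lemma~\ref{lem:pisier}, then \eqref{eq:JB} conditionally on $g$, and then the remaining bounds of Lemma~\ref{lem:sample}. The result is
\[
[J(\Delta)]_p\le\tfrac\pi2[J(Bg')]_p\le C\sqrt p\,\sqrt{p\kappa}=C\theta .
\]
We also record that $[B]_p\le C$ and $[J(x)]_p\le C$.

(b) The three quantities that define admissibility have $L^p$ norm at most $C\theta$. For small $c$, Markov's inequality gives
\[
\mathbb P(\Omega^c)\le3(40C\theta)^p\le e^{-p}\le\kappa/m .
\]

(c) The function $u^TQ_yg=y^TJ(u)^Tg$ is odd, and its gradient is $J(u)y+Dy^TJ(u)^Tg$. By \eqref{eq:norms}, $\|J(u)\|_F\le\sqrt\kappa$. Thus $[J(u)^Tg]_4\le C\sqrt\kappa$, and Lemma~\ref{lem:pisier} gives
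\[
[J(u)y]_4\le\tfrac\pi2[J(u)Dy\,g']_4\le C\sqrt\kappa .
\]
A second use of Lemma~\ref{lem:pisier} proves the first bound. The second follows because $[u^TZg]_4\le C\|Z\|$.

(d) Fix a unit vector $w\in\R^m$, and put
\[
f=w^T\rho=w^T\big(\tilde\Phi-y+\tfrac12F(x)\big).
\]
By \eqref{eq:lip}, the function $g\mapsto\tilde\Phi(g,Zg,y(g))$ has Lipschitz constant at most
\begin{equation}\label{eq:seven}
3+3\|Z\|+\tfrac7{10}\le7 .
\end{equation}
The gradient of $\frac12w^TF(x)$ is $(I+B)^TQ_wx$, whose length is at most $(1+\|B\|)\|J(x)\|$. Hence $\operatorname{Var}f\le C$. Since $f$ vanishes on $\Omega$,
\[
(\E f)^2\le\mathbb P(\Omega^c)\,\E f^2\le\kappa\big(\operatorname{Var}f+(\E f)^2\big).
\]
Therefore $(\E f)^2\le C\kappa$.
\end{proof}

\subsection{Analysis of $\cT$}\label{sec:T}

Expanding $\E xx^T$ in \eqref{eq:T} cancels the term $Z$ and leaves
\begin{equation}\label{eq:Zplus}
Z^+=-\tfrac12\E\big(Q_ygg^T+gg^TQ_y\big)-\tfrac12\E\Delta\Delta^T+Q_{\E\rho}.
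\end{equation}

\begin{lem}\label{lem:invariant}
For small $c$, the map $\cT$ sends $\cX$ into itself.
\end{lem}

\begin{proof}
The function $y^+$ is even and centred, and it is $7$-Lipschitz by \eqref{eq:seven}. The matrix $Z^+$ is symmetric. For a unit vector $u$, formula \eqref{eq:Zplus}, Cauchy--Schwarz and Lemma~\ref{lem:strong} give
\[
|u^TZ^+u|\le[u^TQ_yg]_2+\tfrac12[u^T\Delta]_2^2+|\E\rho|\le C\sqrt\kappa+Cp\kappa .
\]
The right side equals $C(p^{-1/2}+\sqrt{p\kappa})\sqrt{p\kappa}$, which is at most $\sqrt{p\kappa}$ for small $c$.
\end{proof}

Now take two points $(y_1,Z_1)$ and $(y_2,Z_2)$ of $\cX$. We write $\delta$ for the difference of corresponding quantities, and $\mathsf d=[\delta y]_2+\|\delta Z\|_F$ for the distance between the points.

\begin{lem}\label{lem:onestep}
With $\omega=C(\sqrt{p\kappa}+\kappa^{1/4})$, we have
\[
[\delta y^+]_2\le\tfrac1{10}[\delta y]_2+3\|\delta Z\|_F,\qquad\|\delta Z^+\|_F\le\omega\,\mathsf d .
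\]
\end{lem}

\begin{proof}
Centring does not increase the $L^2$ norm, and $[\delta Z\,g]_2=\|\delta Z\|_F$. The first bound therefore follows from \eqref{eq:lip}.

For the second, put $\xi=|\delta y|+|\delta Z\,g|$. Then
\[
[\xi]_2\le\mathsf d,\qquad|\delta x|=|\delta\Delta|\le(1+\|J(g)\|)\,\xi .
\]
We estimate the three terms of \eqref{eq:Zplus} in turn. The first two are tested against a symmetric matrix $H$ with $\|H\|_F=1$.

Since $\delta y$ is centred, the first term contributes
\[
\Big|\E\sum_i\delta y_i\,g^THQ_ig\Big|\le[\delta y]_2\Big(2\sum_i\|HQ_i\|_F^2\Big)^{1/2}\le\sqrt{2\kappa}\,\mathsf d .
\]

For the second term, apply Lemma~\ref{lem:strong}(c) to each row $h_k$ of $H$. This gives
\[
[H\Delta_j]_4^2\le\sum_k[h_k^T\Delta_j]_4^2\le Cp\kappa\qquad(j=1,2).
\]
H\"older's inequality then yields
\[
\big|\E\,\delta\Delta^TH(\Delta_1+\Delta_2)\big|\le[\xi]_2\,\big(1+[J(g)]_4\big)\,[H(\Delta_1+\Delta_2)]_4\le C\sqrt{p\kappa}\,\mathsf d .
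\]

For the third term, note that $\delta\rho$ vanishes on $\Omega_1\cap\Omega_2$. Since $\delta F=\beta(x_1+x_2,\delta x)$, we also have the pointwise bound
\[
|\delta\rho|\le C\big(1+\|J(x_1+x_2)\|\big)\big(1+\|J(g)\|\big)\,\xi .
\]
Both factors in parentheses are bounded in $L^8$, because $p\ge8$. H\"older's inequality with exponents $4,8,8,2$ gives
\[
\|Q_{\E\delta\rho}\|_F=|\E\delta\rho|\le C\,\mathbb P(\Omega_1^c\cup\Omega_2^c)^{1/4}\,\mathsf d\le C\kappa^{1/4}\mathsf d .\qedhere
\]
\end{proof}

\subsection{Analysis of $\cS$}\label{sec:S}

The coefficient $3$ in Lemma~\ref{lem:onestep} prevents us from concluding that $\cT$ contracts. However, it multiplies a difference in $Z$, and one application of $\cT$ makes that difference small.

\begin{lem}\label{lem:twostep}
For small $c$, the map $\cS=\cT\circ\cT$ is a contraction on $\cX$, and $\cT$ has a unique fixed point in $\cX$.
\end{lem}

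\begin{proof}
Choose $c$ so that $\omega\le1/50$. After one step we have $[\delta y^+]_2\le3\mathsf d$ and $\|\delta Z^+\|_F\le\omega\mathsf d$. A second use of Lemma~\ref{lem:onestep} bounds the distance after two steps by
\[
\big(\tfrac3{10}+3\omega+\omega(3+\omega)\big)\mathsf d\le\tfrac12\mathsf d .
\]
Thus $\cS$ has a unique fixed point. Its image under $\cT$ is also fixed by $\cS$, so the two coincide. Conversely, every fixed point of $\cT$ is fixed by $\cS$.
\end{proof}

\subsection{Exact solution}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(y,Z)$ be the fixed point of $\cT$, and put $Y(g)=Z+Q_{y(g)}$. The equation $Z^+=Z$ reads
\[
\tfrac12(\E xx^T-I)=Q_{\E\rho}.
\]
Taking the inner product with each $Q_i$ gives $\frac12\E F(x)=\E\rho$. Since $\E y=0$, it follows that
\[
\E\tilde\Phi=\E\Phi+\E\rho=-\tfrac12\E F(x)+\E\rho=0 .
\]
The equation $y^+=y$ now says that $y=\tilde\Phi$. On $\Omega$ this becomes $y=y-\frac12F(x)$, so $F(x)=0$ there. By Lemma~\ref{lem:strong}(b), the event $\Omega$ has probability at least $1-\kappa/m>0$.

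On $\Omega$, the singular values of $J(g)$ lie in $[0.98,1.02]$ and $\|J(x)-J(g)\|\le1/40$. This proves the claim about $J(x)$, and in particular $x\ne0$. The bound on $\E\|Y\|$ follows from $\|Z\|\le\sqrt{p\kappa}$, Lemma~\ref{lem:strong}(a) and $p\le2\log(m/\kappa)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rank}}\label{sec:proof2}

Let $r=\lceil c^{-1}\kappa\log^2(2m)\rceil$. The matrices $r^{-1/2}Q_i\otimes I_r$ are orthonormal, and the sum of their squares has norm $\kappa/r$. They therefore satisfy Hypothesis~\ref{hyp}. Theorem~\ref{thm:main} supplies $x_1,\dots,x_r\in\R^n$ such that
\[
\sum_lx_l^TQx_l=r\tr Q\qquad\text{for every }Q\in\cL .
\]
Taking $Q=X^{1/2}A_iX^{1/2}$ shows that
\[
X'=\frac1r\sum_lX^{1/2}x_lx_l^TX^{1/2}
\]
solves \eqref{eq:relax}. Its rank is at most $r$.\qed

\section{Examples}\label{sec:examples}

In each application below, symmetry provides the relaxed solution, and Lemma~\ref{lem:schur} reduces the computation of $\kappa$ to a count of dimensions.

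\subsection{Quantum codes}

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
Regard the complex $q^N\times K$ matrices $U$ as a real Euclidean space of dimension $n=2q^NK$. Let $\cL$ be the real span of the symmetric operators $U\mapsto EUH$, where $E$ is Hermitian and acts on at most $d-1$ sites, and $H$ is Hermitian of size $K$. Then $m=VK^2$, and the real trace of such an operator is $2\tr E\,\tr H$.

The space $\cL$ is invariant under conjugation by the maps $U\mapsto(u_1\otimes\dots\otimes u_N)Uu_0$, with all $u_j$ unitary. These maps act irreducibly over $\C$ and include multiplication by $\sqrt{-1}$, so they act irreducibly over $\R$. Lemma~\ref{lem:schur} gives
\[
\kappa=\frac{KV}{2q^N}.
\]
For small $c'$ we have $KV\le q^N$, and hence $\log(2m)\le3N\log q$. Thus Hypothesis~\ref{hyp} holds once $c'$ is small enough.

Theorem~\ref{thm:main} gives a matrix $U$ with $\tr(U^*EUH)=2\tr E\,\tr H$ for all such $E$ and $H$. This means that $U^*EU=2\tr(E)I_K$. Dividing $U$ by $\sqrt{2q^N}$ yields \eqref{eq:pure} for Hermitian $E$, and then for all $E$ by linearity. The case $E=I$ shows that the rescaled matrix is an isometry.
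\end{proof}

Let $h(s)=-s\log s-(1-s)\log(1-s)$. For $d-1\le sN$ and $0<s<1-q^{-2}$, the usual estimate for a Hamming ball gives
\[
V\le\exp\big(N(s\log(q^2-1)+h(s))\big).
\]
Theorem~\ref{thm:gv} therefore has the following asymptotic form.

\begin{cor}\label{cor:gv}
Let $q\ge2$ be any integer, let $0<s<1-q^{-2}$, and suppose that
\[
0\le R<1-\frac{s\log(q^2-1)+h(s)}{\log q}.
\]
Then for all large $N$ there is a pure code with $K=\lceil q^{RN}\rceil$ and $d=\lfloor sN\rfloor+1$.
\end{cor}

\subsection{Uniform states}

Take $R=0$ in Corollary~\ref{cor:gv}. For $q=6$ the condition holds at $s=0.32$, so $\lfloor0.32N\rfloor$-uniform states exist for all large $N$. A product of qubit and qutrit states at their own Gilbert--Varshamov bounds reaches only $s\approx0.189$.

For $q=10$ the condition holds at $s=0.35$, since
\[
0.35\log99+h(0.35)<2.26<\log10 .
\]
No stabilizer state over $\mathbb Z_{10}$ can match this for large $N$. By the Chinese remainder theorem, such a state is a product of a qubit state and a five-level state. If the product is $k$-uniform, then so is its qubit factor, and the shadow bound of Rains \cite{Rains} forces $k\le N/3+2$. Our states therefore exceed every stabilizer state over $\mathbb Z_{10}$ by a margin linear in $N$.

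\subsection{Minimal immersions of spheres}

Minimal immersions of a round sphere $S^\ell$ into spheres are built from spherical harmonics of a single degree $k$ \cite{dCW}, and one asks how small the target can be. For fixed $\ell$, the standard immersion has target dimension of order $k^{\ell-1}$. The Barvinok--Pataki bound, applied to the system below, gives $O(k^{\ell/2})$. Equivariant constructions give $O(k)$ when $\ell=3$ \cite{DZ}. We obtain almost linear growth in every dimension.

\begin{cor}\label{cor:immersion}
For each $\ell\ge2$ there is a constant $C_\ell$ with the following property. For every $k\ge2$, a suitably scaled round $S^\ell$ has a minimal isometric immersion, by harmonics of degree $k$, into a sphere of dimension at most $C_\ell\,k\log^2k$.
\end{cor}

\begin{proof}
Let $\mathcal H_k$ be the space of real spherical harmonics of degree $k$. It is irreducible under $O(\ell+1)$, and its dimension $n$ is of order $k^{\ell-1}$. For $z\in S^\ell$ and $u\in T_zS^\ell$, let $a_{z,u}\in\mathcal H_k$ represent the functional $f\mapsto df_z(u)$. The span $\cL$ of the matrices $a_{z,u}a_{z,u}^T$ is invariant under $O(\ell+1)$.

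For symmetric $X$, the function $(z,u)\mapsto a_{z,u}^TXa_{z,u}$ is the restriction of a polynomial that is homogeneous of degree $2k-2$ in $z$ and of degree $2$ in $u$. Hence $m=\dim\cL=O_\ell(k^\ell)$, and Lemma~\ref{lem:schur} gives $\kappa=O_\ell(k)$.

By symmetry, $|a_{z,u}|^2=\lambda|u|^2$ for some $\lambda>0$. Apply Theorem~\ref{thm:rank} with $X=I$ to a finite spanning subset of the matrices $a_{z,u}a_{z,u}^T$. It gives $f_1,\dots,f_r\in\mathcal H_k$, with $r=O_\ell(k\log^2k)$, such that
\[
\sum_j\big((df_j)_z(u)\big)^2=\lambda|u|^2\qquad\text{for all }z\text{ and }u .
\]
After the metric is scaled, $(f_1,\dots,f_r)$ is an isometric immersion whose components are Laplace eigenfunctions with a common nonzero eigenvalue. Takahashi's theorem \cite{Takahashi} states that any such map is a minimal immersion into a sphere.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that a solution of the semidefinite relaxation persists to the quadratic system whenever $\kappa\le c/\log^2(2m)$. For systems with an irreducible symmetry group, this covers up to order $n/\log^2n$ equations in $n$ unknowns, in place of the earlier order $\sqrt n$. It establishes the asymptotic Gilbert--Varshamov bound for pure codes over every alphabet, with no use of finite fields.

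Several questions remain. We do not know whether a small absolute bound on $\kappa$ suffices. Our logarithms come from two successive uses of the Khintchine inequality, and Remark~\ref{rmk:sharp} shows only that the constant could not exceed $1/2$. The proof uses a Kirszbraun extension and expectations over the sample, so we make no claim of an efficient algorithm. It also gives no efficient encoder or decoder for the codes. Finally, the passage from a Lipschitz bound to operator norm bounds is not specific to degree two, and it may extend to systems of higher degree, such as those that define spherical designs.

\appendix
\section{Codes that need not be pure}

The difficulty in Theorem~\ref{thm:gv} is that the right side of \eqref{eq:pure} is prescribed. If it may be any scalar matrix, a short argument applies to arbitrary noise. We include it for comparison. It does not use the Newton scheme, and it is modelled on Roudneff's variational proof of Tverberg's theorem \cite{Roudneff}. The bounds in \cite{KLV,LiPoon,Weaver} require an ambient dimension of order $D^2K$ for $D$ error operators. We have not seen the linear bound below in print, but we make no claim of priority for it.

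\begin{lem}
Let $E_1,\dots,E_D$ be Hermitian operators on $\C^M$, where $M>(D+1)K$. Then there is an isometry $U:\C^K\to\C^M$ such that every $U^*E_iU$ is scalar.
\end{lem}

\begin{proof}
Let $Y_i$ be the traceless part of $M_i=U^*E_iU$, and choose an isometry $U$ that minimizes $\Psi=\sum_i\|Y_i\|_F^2$. Denote its columns by $u_1,\dots,u_K$. By the assumption on $M$, there is a unit vector $v$ orthogonal to all the vectors $u_a$ and $E_iu_a$.

Replace a single column $u_a$ by $\sqrt{1-s}\,u_a+\sqrt s\,v$, which preserves the isometry property. The right derivative of $M_i$ at $s=0$ is
\[
-\tfrac12\big(e_ae_a^*M_i+M_ie_ae_a^*\big)+(v^*E_iv)\,e_ae_a^* .
\]
Summing over $a$ gives $-M_i+(v^*E_iv)I$, so the $K$ corresponding derivatives of $\Psi$ add up to $-2\Psi$. Each of them is nonnegative by minimality. Hence $\Psi=0$.
\end{proof}

\end{document}
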